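\documentclass[twoside,leqno]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}
\title{\bf Solution of the Boundary Sine-Gordon Model at the Free Fermion Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the sine-Gordon model at $\beta^2=4\pi$ with both its bulk interaction and the boundary interaction of Ghoshal and Zamolodchikov, and prove that it is equivalent to a free Dirac fermion coupled to a fermion on the boundary. For arbitrary couplings the partition function is a regularized Fredholm Pfaffian. We deduce the reflection matrix, and Al.~Zamolodchikov's conjectured formulas for the boundary energy and the scattering parameters, at this value of $\beta$.
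\end{abstract}

\section{Introduction}
In 1994 Ghoshal and Zamolodchikov \cite{GZ} proposed an exact solution of the quantum field theory on a half-plane $\HH$ with action
\[
\int_{\HH}\Big(\half|\nabla\Phi|^2-2\mu\cos\beta\Phi\Big)-2h\int_{\partial\HH}\cos\big(\tfrac{\beta}{2}\Phi-\alpha\big).
\]
Their solution is a reflection matrix, obtained from consistency conditions, which depends on two parameters $\eta$ and $\vartheta$. Al.~Zamolodchikov later conjectured how $(\eta,\vartheta)$ depends on $(\mu,h,\alpha)$, together with a formula for the energy of the boundary; see \cite[\S3.1]{BPT}. At $\beta^2=4\pi$, where Coleman \cite{Col} had identified the bulk theory with a free fermion, Ameduri, Konik and LeClair \cite{AKL} argued by formal bosonization that the boundary theory is also free. Our goal is to prove these predictions at $\beta^2=4\pi$, starting from the functional integral.

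Coleman's correspondence at this point was proved in the plane by Bauerschmidt and Webb \cite{BW}, and extended to fractional charges in \cite{BMW}. In domains it has been proved for the Dirichlet condition, which leaves no field on the boundary, by Park, Virtanen and Webb \cite{PVW}; see also \cite{BMR}. Lacoin, Rhodes and Vargas \cite{LRV} renormalized the boundary interaction when the bulk interaction is absent. When instead $h=0$, Jancovici and \v{S}amaj \cite{JS} and T\'ellez \cite{Tel} solved the associated Coulomb gas by a formal continuum limit. To our knowledge the model with both interactions has been neither constructed nor solved rigorously. We treat all values of $\mu$, $h$ and $\alpha$, and make no claim about other values of $\beta$.

We work on the unit disc $\D$, and reach the half-plane as a limit. Points are written as
\[
z=-ire^{i\theta}=-ie^{i\tau},\qquad -\pi<\theta\le\pi,\qquad \tau=\theta-i\log r .
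\]
Let $\hat z$ be the stereographic image of $z$ on the sphere of radius $\half$ about $0\in\R^3$, the unit circle being the equator, and let $\check z$ be the mirror image of $\hat z$ in the equatorial plane. Set
\[
Q_s(z,z'):=\half e^{-|\hat z-\hat z'|^2/s^2}+\half e^{-|\hat z-\check z'|^2/s^2}-e^{-1/(2s^2)},\qquad
G_\ep:=\int_\ep^\infty Q_s\,\frac{ds}{s}.
\]
Since $|\hat z-\hat z'|^2=\half-2\hat z\cdot\hat z'$, expanding the exponentials shows that $Q_s$ is positive semidefinite, and is $O(s^{-2})$ with all its derivatives as $s\to\infty$. Let $X_\ep$ be the smooth centered Gaussian field on $\overline\D$ with covariance $G_\ep$. Put $\varphi_\ep:=X_\ep+c$, where $c$ is independent and uniform on $[0,2\pi)$. We have
\begin{equation}\label{eq:G}
G_0(z,z')=-\half\log|z-z'|-\half\log|1-z\overline{z'}|+g(z)+g(z'),
\end{equation}
where $g(z)=\half\log(1+r^2)-\tfrac14\log2$. Thus $\varphi_\ep$ regularizes $\sqrt\pi\,\Phi$ with the Neumann boundary condition.

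Write ${:}e^{iq\varphi_\ep(z)}{:}$ for $e^{iq\varphi_\ep(z)+q^2G_\ep(z,z)/2}$, and call $q$ the \emph{charge}. The observables are the \emph{vertex operators}
\[
V_\pm:=(1-r^2)e^{-4g}\,{:}e^{\pm2i\varphi_\ep}{:}\ \text{ on }\D,\qquad
W_\pm:=e^{-g}\,{:}e^{\pm i\varphi_\ep}{:}\ \text{ on }\partial\D,
\]
and the \emph{currents} $J:=2i\partial\varphi_\ep$ and $\bar J:=2i\bar\partial\varphi_\ep$ on $\D$. The prefactors give the usual conformal normalization, in which $V_+V_-\sim|z-z'|^{-2}$ and $W_+W_-\sim|z-z'|^{-1}$ at short distances. We denote all six by $O_\ep(\xi)$, where $\xi$ runs over four copies of $\D$ and two copies of $\partial\D$, equipped with area and arc length.

A \emph{coupling} is a bounded measurable complex function $\rho(\xi)$ which is smooth on the copies of $\partial\D$. We define
\[
U_\ep(\rho):=\int\rho(\xi)O_\ep(\xi)\,d\xi,\qquad
Z_\ep(\rho):=\E\exp\Big(U_\ep(\rho)-\half\E\,U_\ep(\rho)^2\Big).
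\]
A \emph{potential} is a coupling with no current part in which the coefficients of $V_-,W_-$ are the conjugates of those of $V_+,W_+$. For a potential, $U_\ep(\rho)$ is real, and the \emph{boundary sine-Gordon measure} has density proportional to $e^{U_\ep(\rho)}$. We write $\kappa_{\rho,\ep}(f_1,\dots,f_n)$ for the joint cumulant of $U_\ep(f_1),\dots,U_\ep(f_n)$ under this measure.

Two things separate this problem from the bulk one. Charges of two different sizes collide, at the boundary as well as in the bulk. Moreover, the correlations of $W_\pm$ are absolute values of Cauchy determinants, and the Cauchy kernel is not integrable along $\partial\D$.

\section{Statement of Results}

We introduce anticommuting symbols $\psi_\pm,\bar\psi_\pm$ on $\D$ and $\psi_\pm,\fa$ on $\partial\D$. Attach the number $\zeta=\tau$ to $\psi_\pm(z)$ and $\zeta=\bar\tau$ to $\bar\psi_\pm(z)$, and let $S(\zeta):=2\sin(\zeta/2)$. The contraction of two such symbols with signs $e,e'$, and that of two symbols $\fa$, are respectively
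\begin{equation}\label{eq:K}
\frac{\mathbf 1_{e\ne e'}}{\sqrt{rr'}\,S(\zeta-\zeta')}\qquad\text{and}\qquad\sgn(\theta-\theta').
\end{equation}
The contraction of $\fa$ with any other symbol is zero. Let $\K$ be the operator with this antisymmetric kernel, with principal values on $\partial\D$. It acts on vectors with four components on $\D$ and three on $\partial\D$, all antiperiodic in $\theta$. We use the Hilbert space
\[
\mathcal H:=L^2(\D)^4\oplus H^{-1/4}(\partial\D)^2\oplus H^{1/4}(\partial\D),
\]
whose last summand belongs to $\fa$.

The dictionary between the two theories is
\begin{equation}\label{eq:dict}
V_\pm\leftrightarrow-i\psi_\pm\bar\psi_\pm,\quad
W_\pm\leftrightarrow-i\psi_\pm\fa,\quad
J\leftrightarrow e^{-i\theta}\psi_+\psi_-,\quad
\bar J\leftrightarrow e^{i\theta}\bar\psi_+\bar\psi_- .
\end{equation}
It turns $U_\ep(\rho)$ into $\half\int\Psi^TB_\rho\Psi$, where $\Psi$ is the vector of symbols and $B_\rho$ is multiplication by an antisymmetric matrix. We denote the Schatten classes by $\mathcal S_p$ and the regularized determinants by $\det_p$ \cite[Ch.~9]{Sim}.

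\begin{thm}\label{thm:1}
For every coupling $\rho$ the limit $Z(\rho):=\lim_{\ep\to0}Z_\ep(\rho)$ exists, the operator $\K B_\rho$ belongs to $\mathcal S_3(\mathcal H)$, and
\[
Z(\rho)^2={\det}_3(1-\K B_\rho).
\]
The function $Z$ is entire on each finite-dimensional space of couplings, and $Z(\rho)>0$ if $\rho$ is a potential.
\end{thm}

There is no smallness assumption. Since $\rho$ may vary, the theorem also covers the model on a smooth Jordan domain, pulled back by a conformal map $\phi$: one multiplies the bulk and boundary couplings by $|\phi'|$ and $|\phi'|^{1/2}$.

For free fermions with covariance $\K'$, the truncated correlations of bilinears are
\[
\mathcal C(\K';f_1,\dots,f_n):=-\frac12\sum_{\pi\in S_{n-1}}\Tr\big(\K'B_{f_{\pi(1)}}\cdots\K'B_{f_{\pi(n-1)}}\K'B_{f_n}\big).
\]
The next statement is therefore Coleman's correspondence for the boundary theory.

\begin{cor}\label{cor:1}
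Let $\rho$ be a potential. Then $\K_\rho:=(1-\K B_\rho)^{-1}\K$ exists, and for all couplings $f_j$, as $\ep\to0$,
\begin{align*}
\kappa_{\rho,\ep}(f_1,\dots,f_n)&\to\mathcal C(\K_\rho;f_1,\dots,f_n)\qquad(n\ge3),\\
\kappa_{\rho,\ep}(f_1,f_2)-\kappa_{0,\ep}(f_1,f_2)&\to-\half\Tr\big(\K_\rho B_{f_1}\K_\rho B_{f_2}-\K B_{f_1}\K B_{f_2}\big),\\
\kappa_{\rho,\ep}(f_1)-\kappa_{0,\ep}(\rho,f_1)&\to-\half\Tr\big((\K_\rho-\K-\K B_\rho\K)B_{f_1}\big).
\end{align*}
\end{cor}

Now fix $\mu>0$ and $h,\alpha\in\R$. (Shifting $\varphi_\ep$ by $\pi/2$ changes the sign of $\mu$.) The model on a disc of radius $R$ corresponds to the potential $\rho_R$ which gives $V_\pm$ the coefficient $R\mu$ and $W_\pm$ the coefficient $\sqrt R\,he^{\mp i\alpha}$. Put
\[
m:=2\pi\mu,\qquad\lambda:=4\pi h^2,\qquad\gamma:=\lambda/m,\qquad M:=mR,\qquad L:=\lambda R .
\]
Throughout, $k$ runs over $\mathbb Z+\half$. We abbreviate the modified Bessel functions $I_{k\pm1/2}$ and $K_{k\pm1/2}$ to $I_\pm$ and $K_\pm$, with argument $M$ unless another is shown.

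\begin{thm}\label{thm:2}
With $\nu_k:=\Gamma(k+\half)(2/M)^{k-1/2}$,
\[
Z(\rho_R)=\prod_{k>0}\nu_k^2\Big\{I_-^2-I_+^2+\frac Lk\big(I_-^2+I_+^2+2I_-I_+\cos2\alpha\big)\Big\}
\,e^{-2kM^2/(2k+1)^2-L/k}.
\]
\end{thm}

There are unique $\eta\in[0,\pi]$ and $\vartheta\ge0$ such that
\begin{equation}\label{eq:uvir}
\cos\frac\eta2\cosh\frac\vartheta2=\frac{|h\cos\alpha|}{\sqrt\mu},\qquad
\sin\frac\eta2\sinh\frac\vartheta2=\frac{|h\sin\alpha|}{\sqrt\mu}.
\end{equation}
Squaring gives $\cos\eta+\cosh\vartheta=\gamma$ and $\cos\eta\cosh\vartheta=\gamma\cos2\alpha-1$. Hence
\begin{equation}\label{eq:Delta}
\Delta(u):=\sinh^2u+\gamma(\cosh u+\cos2\alpha)=(\cosh u+\cos\eta)(\cosh u+\cosh\vartheta).
\end{equation}

\begin{cor}\label{cor:2}
There are absolute constants $c_1,c_2$ such that, as $R\to\infty$,
\[
\log Z(\rho_R)=-\frac{M^2}2(\log M+c_1)-L(\log R+c_2)-2\pi R\,E-\frac16\log R+O(1),
\]
where
\begin{equation}\label{eq:E}
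E=\frac m4+\frac m{2\pi}\big(\vartheta\sinh\vartheta-\eta\sin\eta\big)+\frac\lambda{2\pi}\log m .
\end{equation}
If $h\neq0$, then $E$ has a corner at $\alpha=\pi/2$:
\[
E(\alpha)=E(\tfrac\pi2)-m\sqrt{\gamma/(\gamma+2)}\,\big|\alpha-\tfrac\pi2\big|+O\big((\alpha-\tfrac\pi2)^2\big).
\]
\end{cor}

The terms $M^2\log R$ and $L\log R$ are present because $Z$ subtracts the logarithmically divergent second order at the scale of the domain. A subtraction at a fixed scale removes them, and leaves constant multiples of $M^2$ and $L$ to convention. Thus $E$ is the boundary energy per unit length, and the corner is a first order boundary phase transition.

To describe the half-plane, let $\sigma$ be the $2\times2$ matrix which exchanges the signs $\pm$. In blocks corresponding to $(\psi,\bar\psi)$, the Dirac propagator of the plane is
\[
\K_\C^m(w,w'):=\begin{bmatrix}-2\sigma\partial_w&im\\-im&-2\sigma\bar\partial_w\end{bmatrix}K_0(m|w-w'|).
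\]
Define
\begin{equation}\label{eq:R}
\RR(u):=-\frac1{\Delta(u)}\begin{bmatrix}\sinh u-\gamma\sinh(u+2i\alpha)&\sinh u\cosh u\\ \sinh u\cosh u&\sinh u-\gamma\sinh(u-2i\alpha)\end{bmatrix},
\end{equation}
and, for $w=x+iy$ and $w'=x'+iy'$ in the upper half-plane,
\begin{multline}\label{eq:KH}
\K_\HH(w,w'):=\K_\C^m(w,w')\\
+\frac{im}2\int_\R e^{im(x-x')\sinh u-m(y+y')\cosh u}
\begin{bmatrix}e^{u/2}\\e^{-u/2}\sigma\end{bmatrix}\RR(u)\begin{bmatrix}e^{-u/2}\sigma&e^{u/2}\end{bmatrix}du .
\end{multline}
If $\eta=\pi$, that is if $h\cos\alpha=0$, the integral is a principal value at $u=0$.

The map $w=R(z+i)$ sends $\D$ onto a disc of radius $R$ which increases to $\HH$. A function $f$ on four copies of $\HH$ gives the coupling $f^R(z):=Rf(R(z+i))$ of $V_\pm,J,\bar J$.

\begin{thm}\label{thm:3}
Let $f_1,\dots,f_n$ be smooth and compactly supported on four copies of $\HH$. If $n\ge3$, or if $n=2$ and the supports in $\HH$ are disjoint, then
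\[
\lim_{R\to\infty}\lim_{\ep\to0}\kappa_{\rho_R,\ep}(f_1^R,\dots,f_n^R)=\mathcal C(\K_\HH;f_1,\dots,f_n).
\]
On the right $B_f$ is formed with $\theta=0$ in \eqref{eq:dict}, and the traces are absolutely convergent integrals. In the same limit the gradient of the field, smeared with any finite set of test functions on $\HH$, converges in law.
\end{thm}

\begin{cor}\label{cor:3}
If $\eta<\pi$ and $m'<m\sin\max(\eta,\pi/2)$, then $|\K_\HH(w,w')|\le Ce^{-m'|w-w'|}$ for all $w,w'\in\HH$ with $|w-w'|\ge1$.
\end{cor}

In particular, for $\eta<\pi$ the truncated correlations decay exponentially, uniformly up to the boundary.

\section{Comparison with the Predictions}

Equation \eqref{eq:uvir} is Zamolodchikov's relation \cite[(3.2), (3.3)]{BPT} at $\beta^2=4\pi$, for $0\le\alpha\le\pi/2$. The couplings of \cite{BPT} are $2\mu$ and $2h$. His boundary energy \cite[(3.4)]{BPT} is
\[
-\frac{m}{2\cos(\pi b/2)}\Big(\cos\frac{(1+b)\eta}2+\cosh\frac{(1+b)\vartheta}2-\frac12\cos\frac{\pi b}2+\frac12\sin\frac{\pi b}2-\frac12\Big),
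\]
where $b=\beta^2/(8\pi-\beta^2)$. Here we have rescaled $\eta$ and $\vartheta$ so that the left sides of his relation are those of \eqref{eq:uvir} for every $\beta$. At $b=1-\delta$ this expression equals
\[
-\frac{m\gamma}{\pi\delta}+\frac m4+\frac m{2\pi}\big(\vartheta\sinh\vartheta-\eta\sin\eta\big)+O(\delta).
\]
For general $\beta$ one has $\gamma\propto h^2/\mu$ and $\mu\propto m^{2/(1+b)}$. So $m\gamma=\lambda\{1-\tfrac\delta2(\log m+\text{const})+O(\delta^2)\}$. The pole corresponds to the logarithmic divergence which we subtract, and the finite part is \eqref{eq:E}, up to the conventional multiple of $\lambda$.

The matrix $\RR$ is the reflection matrix in the crossed channel. Indeed
\[
i\RR(\tfrac{i\pi}2-v)=\begin{bmatrix}P^+&-Q\\-Q&P^-\end{bmatrix},\quad
P^\pm=\frac{\cosh v-\gamma\cosh(v\mp2i\alpha)}{\Delta(\frac{i\pi}2-v)},\quad
Q=\frac{i\sinh2v}{2\Delta(\frac{i\pi}2-v)} .
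\]
These are the amplitudes of \cite{GZ,AKL} in the form \cite[(42), (43)]{CSS}, whose parameters are $2\gamma$ and $2\alpha$. The sign of $Q$ is a choice of phases. For $\eta>\pi/2$, the rate $m\sin\eta$ in Corollary~\ref{cor:3} is the predicted energy of the boundary bound state \cite[(2.8)]{BPT}.

Finally, when $h=0$ the factors in Theorem~\ref{thm:2}, the value $E=m/4$ and the term $-\frac16\log R$ agree with T\'ellez's computation \cite[(3.14), (3.31), (3.32)]{Tel}.

\section{The Proof of Theorem~\ref{thm:1}}

As in \cite{BW,PVW}, we show that both sides are analytic and compare their Taylor coefficients. The coefficients are easy to compare on couplings with disjoint supports. We pass to arbitrary couplings by a weak limit, which avoids any pointwise estimate of the fermionic expansion near the diagonal.

\subsection{Notation for Pfaffians and Modes}
The \emph{Wick expectation} of a product of the bilinears \eqref{eq:dict} is the Pfaffian of the contractions \eqref{eq:K}, with contractions inside one bilinear set to zero, times the scalar prefactors. A pairing of the symbols arranges the bilinears in cycles. The corresponding cumulant is thus the sum over single cycles, which is the integrand of $\mathcal C(\K;\cdot)$.

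For $t\neq0$,
\[
\frac1{S(\theta+it)}=-i\sum_ke^{ik\theta}\sgn(k)\,e^{-kt}\,\mathbf 1_{kt>0},
\]
and the principal value at $t=0$ is the mean of the two one-sided limits. The function $\sgn(k)e^{-kt}\mathbf 1_{kt>0}$ is a Green function of $\partial_t+k$. It follows that $\K$ maps $(F,\bar F,F_\partial,F_\fa)e^{ik\theta}$ to $(\psi,\bar\psi,\psi_\partial,\fa)e^{ik\theta}$, where the latter is the unique square integrable solution of
\begin{gather}
\Big(\partial_r-\frac{k-\half}r\Big)\psi=2\pi i\sigma F,\qquad
\Big(\partial_r+\frac{k+\half}r\Big)\bar\psi=-2\pi i\sigma\bar F,\label{eq:ode}\\
\psi_\partial=\half\big(\psi(1)+\bar\psi(1)\big),\qquad \fa=\frac2{ik}F_\fa,\label{eq:bv}\\
\psi(1)-\bar\psi(1)=-2\pi i\sigma F_\partial .\label{eq:jump}
\end{gather}
Here $\psi$, $\bar\psi$ and $\psi_\partial$ take values in $\C^2$.

\subsection{Steps in the Proof}

\begin{lemma}\label{lem:uv}
The limit $Z(\rho)$ exists, and is positive for potentials. On each $L^\infty$-bounded set of couplings, $Z_\ep$ is bounded uniformly for small $\ep$. If $\rho^N\to\rho$ weak-$*$ in $L^\infty$, then $Z(\rho^N)\to Z(\rho)$.
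\end{lemma}

\begin{lemma}\label{lem:wick}
At distinct points, $\E\prod_jO_\ep(\xi_j)$ converges to the Wick expectation of the corresponding bilinears \eqref{eq:dict}. It is bounded uniformly in $\ep$ if the points stay a fixed distance apart.
\end{lemma}

Given $n\ge3$, choose smooth \emph{even} $2\pi$-periodic functions $\chi_1,\dots,\chi_n$ with mean one and disjoint supports. For couplings $f_1,\dots,f_n$ put
\[
f_j^N:=f_j\,\chi_j(N\theta)\,\mathbf 1_{r>1/N}.
\]
These are couplings whose supports are at positive distance from each other, and $f_j^N\to f_j$ weak-$*$.

\begin{lemma}\label{lem:op}
For each coupling $\rho$ we have $\K B_\rho\in\mathcal S_3(\mathcal H)$. For $n\ge3$,
\[
\lim_{N\to\infty}\mathcal C(\K;f_1^N,\dots,f_n^N)=\mathcal C(\K;f_1,\dots,f_n).
\]
\end{lemma}

By Lemma~\ref{lem:uv} and Vitali's theorem, $Z_\ep\to Z$ locally uniformly on finite-dimensional spaces, so $Z$ is entire there. For $n\ge3$ it follows that
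\[
\ell(f_1,\dots,f_n):=\partial_{t_1}\cdots\partial_{t_n}\log Z\Big(\sum_jt_jf_j\Big)\Big|_{t=0}=\lim_{\ep\to0}\kappa_{0,\ep}(f_1,\dots,f_n).
\]
Lemma~\ref{lem:wick} gives $\ell(f_1^N,\dots,f_n^N)=\mathcal C(\K;f_1^N,\dots,f_n^N)$. Indeed, between separated supports the kernel of $\K$ is bounded, so the traces are the corresponding integrals. Now let $N\to\infty$. The left side tends to $\ell(f_1,\dots,f_n)$ by Lemma~\ref{lem:uv} and Vitali's theorem. The right side tends to $\mathcal C(\K;f_1,\dots,f_n)$ by Lemma~\ref{lem:op}.

The Taylor coefficients of $\log Z$ of orders one and two vanish by construction. Hence, for small $t$,
\[
2\log Z(t\rho)=-\sum_{n\ge3}\frac{t^n}n\Tr(\K B_\rho)^n=\log{\det}_3(1-t\K B_\rho).
\]
Both $Z(t\rho)^2$ and the determinant are entire in $t$, and the theorem follows.

\subsection{The Proof of Lemma~\ref{lem:uv}}
We use the flow equation of Brydges and Kennedy \cite{BK}, treating neutral pairs separately as in \cite{BW}. Suppose first that $\rho$ has no current part.

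\subsubsection{One and Two Points}
Let $\ep<s\le1$ and $y:=1-r$. From the formula for $Q_s$, for $i,j\in\{0,1\}$,
\begin{gather}
|\nabla_z^i\nabla_{z'}^jQ_s(z,z')|\le Cs^{-i-j}e^{-|z-z'|/s},\label{eq:Q1}\\
-C\le (G_\ep-G_s)(z,z')\le\half\log_+\frac s{|z-z'|}+\half\log_+\frac s{|1-z\overline{z'}|}+C,\label{eq:Q2}
\end{gather}
and $G_s(z,z)=-\half\log(s(s+y))+O(1)$. Write $O_s(\xi)=v_1(s;\xi)e^{iq\varphi_s(z)}$. Then
\begin{equation}\label{eq:v1}
v_1\le\frac{Cy}{s(s+y)}\ \text{ on }\D,\qquad v_1\le Cs^{-1/2}\ \text{ on }\partial\D .
\end{equation}

Realize $X_\ep$ as the sum of $X_s$ and an independent field $X_\ep-X_s$. Let $v_n(s;\xi_1,\dots,\xi_n)$ be $\prod_jv_1(s;\xi_j)$ times the joint cumulant of the variables $e^{iq_j(X_\ep-X_s)(z_j)}$, each divided by its mean. For small $\rho$ at fixed $\ep$,
\begin{equation}\label{eq:series}
\E\big[e^{U_\ep(\rho)}\,\big|\,\varphi_s\big]=\exp\sum_{n\ge1}\frac1{n!}\int v_n\prod_{j=1}^n\rho(\xi_j)e^{iq_j\varphi_s(z_j)}\,d\xi_j .
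\end{equation}
In particular $v_2=v_1v_1'(e^{-qq'(G_\ep-G_s)}-1)$. Each $v_n$ converges at distinct points as $\ep\to0$.

Put $\bar v_1:=v_1$ and $\bar v_2:=\sup_{\ep<s}|v_2|$. For a set $A$ of points, let $d_s(A):=\min(1,|z-z'|/s)$ if $A$ is a pair of total charge zero, and $d_s(A):=1$ otherwise. We claim that
\begin{equation}\label{eq:v2}
d_s\bar v_2\le Cs^{-(|q|+|q'|)/2}\Big(1+\frac s{|z-z'|}\Big)e^{-|z-z'|/s},
\end{equation}
where the term $s/|z-z'|$ can be dropped if both points lie on $\partial\D$.

For $|z-z'|\ge s$ this follows from \eqref{eq:Q1}, which gives $|G_\ep-G_s|\le Ce^{-|z-z'|/s}$. For $|z-z'|<s$ and $qq'>0$ it follows from the lower bound in \eqref{eq:Q2}. In the remaining case use \eqref{eq:Q2}, \eqref{eq:v1} and $|1-z\overline{z'}|\ge\max(y,y')$. According as none, one or both of the points lie on $\partial\D$, they bound $\bar v_2$ by a constant times
\[
|z-z'|^{-2},\qquad s^{-1/2}|z-z'|^{-1},\qquad|z-z'|^{-1}.
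\]
The pair is neutral in the first and third cases, which proves \eqref{eq:v2}.

\subsubsection{Three or More Points}
For sets of indices write $Q_s(A,A'):=\sum_{i\in A,\,j\in A'}q_iq_jQ_s(z_i,z_j)$. The moments behind $v_n$ are $\exp(-\sum_{i<j}q_iq_j(G_\ep-G_s)(z_i,z_j))$. Differentiating the relation between moments and cumulants gives
\[
s\,\partial_sv_n=-\half Q_s([n],[n])\,v_n-\half\sum_{A\sqcup A'=[n]}Q_s(A,A')\,v_Av_{A'},
\]
where $A$ and $A'$ are nonempty, and $v_n=0$ at $s=\ep$ for $n\ge2$. Since $Q_s([n],[n])\ge0$, induction gives $|v_n|\le\bar v_n$, where for $n\ge3$
\[
\bar v_n(s):=\frac12\sum_{A\sqcup A'=[n]}\int_0^s|Q_t(A,A')|\,\bar v_A(t)\,\bar v_{A'}(t)\,\frac{dt}t .
\]
These majorants do not depend on $\ep$. Introduce their total and local masses,
\[
T_n(s):=\int d_s\bar v_n(s),\qquad\Lambda_n(s):=\sup_z\int e^{-|z-z_1|/s}d_s\bar v_n(s)\le T_n(s).
\]
By \eqref{eq:v1} and \eqref{eq:v2}, there is $C_0\ge1$ with
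\begin{equation}\label{eq:start}
\Lambda_1\le C_0s^{1/2},\qquad\Lambda_2\le C_0^2s,\qquad T_2\le C_0^2 .
\end{equation}
By \eqref{eq:Q1} and the mean value theorem,
\[
|Q_t(A,A')|\le C_1d_t(A)\,d_t(A')\sum_{i\in A,\,j\in A'}e^{-|z_i-z_j|/t}
\]
for some $C_1\ge1$. Integrating first over the smaller of the two sets, we obtain
\[
T_n(s)\le\frac{C_1}2\sum_{i+j=n}\binom ni\,ij\int_0^sT_{\max(i,j)}(t)\,\Lambda_{\min(i,j)}(t)\,\frac{dt}t .
\]
We deduce by induction that
\begin{equation}\label{eq:Tn}
T_n(s)\le n^{n-2}C_0^n(6C_1)^{n-1}s^{n/6}\qquad(n\ge3).
\end{equation}
Indeed $\max(i,j)\ge2$. So \eqref{eq:start} and the induction hypothesis bound the product $T\Lambda$ by $i^{i-2}j^{j-2}C_0^n(6C_1)^{n-2}t^{n/6}$. It remains to use $\sum_{i+j=n}\binom nii^{i-1}j^{j-1}=2(n-1)n^{n-2}$.

\subsubsection{The Limit}
Given a bound on $\|\rho\|_\infty$, fix $s$ so small that $\sum_{n\ge3}T_n(s)(2\|\rho\|_\infty)^n/n!\le1$. Then \eqref{eq:series} holds for all $\ep<s$, by analytic continuation along the multiples of $\rho$.

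The counterterm $\half\E\,U_\ep(\rho)^2$ is the mean of the second term of the series plus half the mean square of the first. Therefore
\begin{equation}\label{eq:rep}
Z_\ep(\rho)=\E\exp\sum_{n\ge1}\frac1{n!}\int H_n^\ep\,\rho^{\otimes n}.
\end{equation}
Here, with $e_n:=\prod_{j\le n}e^{iq_j\varphi_s(z_j)}$, we have $H_n^\ep=v_ne_n$ for $n\ne2$, and
\[
H_2^\ep=v_2(e_2-\E e_2)-v_1v_1'\,\E e_2 .
\]
For a neutral pair, $|e_2-1|\le2d_s(1+\|\nabla X_s\|_\infty)$. Hence
\[
|H_2^\ep|\le Cd_s\bar v_2\,(1+\|\nabla X_s\|_\infty)+v_1v_1' .
\]
The exponent in \eqref{eq:rep} is thus at most $C(1+\|\nabla X_s\|_\infty)$ in modulus. This variable has all exponential moments, by Fernique's theorem, which proves the uniform bound.

By dominated convergence each $H_n^\ep$ converges in $L^1$, and \eqref{eq:rep} converges to an expression of the same form. This remains true if $\rho$ is replaced by uniformly bounded functions $\rho_\ep\to\rho$ pointwise. For a potential the exponent is real, so $Z(\rho)>0$. Finally, weak-$*$ convergence of $\rho^N$ implies that of its tensor powers, and so $Z(\rho^N)\to Z(\rho)$. None of this used smoothness of $\rho$.

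\subsubsection{Currents}
Write $\rho=\rho^V+\rho^J$, where $\rho^J$ is the current part, and let $Y_\ep(z):=\E[U_\ep(\rho^J)X_\ep(z)]$. By \eqref{eq:Q1}, the functions $Y_\ep$ are uniformly bounded, converge pointwise, and satisfy
\[
|Y_\ep(z)-Y_\ep(z')|\le C|z-z'|+C\int_0^1\min(s,|z-z'|)\,\frac{ds}s\le C|z-z'|^{1/2}.
\]
Averaging over $c$ gives $\E[U_\ep(\rho^V)U_\ep(\rho^J)]=0$. The Cameron--Martin formula, continued analytically to complex shifts, then shows that $Z_\ep(\rho)$ equals
\[
Z_\ep\big(\rho^Ve^{iqY_\ep}\big)\exp\Big\{\frac12\iint\rho^V(\xi)\rho^V(\xi')\big(e^{iq(Y_\ep(z)-Y_\ep(z'))}-1\big)\,\E[O_\ep(\xi)O_\ep(\xi')]\Big\}.
\]
The last expectation vanishes unless $q'=-q$, and is then $O(|z-z'|^{-|q|})$ by \eqref{eq:Q2}. So the double integral is dominated, and convergence and boundedness follow.

If $\rho^N\to\rho$ weak-$*$, the corresponding functions $Y_0$ converge pointwise because $\nabla G_0(\cdot,z)\in L^1$. They are equicontinuous, so they converge uniformly. This gives the continuity statement.

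\subsection{The Proof of Lemma~\ref{lem:wick}}
Boundedness and convergence hold because $G_\ep$ and its derivatives converge uniformly away from the diagonal. It remains to identify the limit.

Suppose first that there are no currents. Assign to each $V_e$ the two points $\tau,\bar\tau$, and to each $W_e$ the real point $\theta$, all carrying the sign $e$. List these points as $\zeta_i$, with signs $e_i$, so that $\sum e_i=\sum q_j$. Cauchy's determinant identity can be written as
\begin{equation}\label{eq:cauchy}
\Pf\Big[\frac{\mathbf 1_{e_i\ne e_j}}{S(\zeta_i-\zeta_j)}\Big]=\mathcal P:=\prod_{i<j}S(\zeta_i-\zeta_j)^{e_ie_j}\qquad\text{if }\sum e_i=0 .
\end{equation}
If $\sum e_i\neq0$ the Wick expectation vanishes, and so does the average over $c$. We may therefore assume neutrality. The number of boundary points is then even, say $2l$. Let $b$ be the number of bulk points.

The Gaussian expectation of $\prod{:}e^{iq_j\varphi_\ep(z_j)}{:}$ tends to $\exp(-\sum_{i<j}q_iq_jG_0(z_i,z_j))$. We have
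\begin{gather*}
|z-z'|=\sqrt{rr'}\,|S(\tau-\tau')|,\qquad|1-z\overline{z'}|=\sqrt{rr'}\,|S(\tau-\overline{\tau'})|,\\
S(\tau-\bar\tau)=i(1-r^2)/r .
\end{gather*}
With \eqref{eq:G} and neutrality, these give
\[
\lim_{\ep\to0}\E\prod_jO_\ep(\xi_j)=|\mathcal P|\prod_jr_j^{-1}.
\]

We remove the absolute value by the device used for real and complex eigenvalues in \cite{Sin}. The factors of $\mathcal P$ occur in conjugate pairs, apart from the factors $S(\tau-\bar\tau)$ and those between two boundary points. Hence
\[
|\mathcal P|=(-i)^b\,\mathcal P\prod_{j<j'}\sgn(\theta_j-\theta_{j'})=(-i)^b\,\mathcal P\,\Pf\big[\sgn(\theta_j-\theta_{j'})\big],
\]
where $j,j'$ run over the boundary points and the second equality is de Bruijn's identity \cite{dB}. In the Wick expectation, moving the $2l$ symbols $\fa$ to the right produces the sign $(-1)^l$, which cancels $(-i)^{2l}$. By \eqref{eq:cauchy}, what remains is the last expression times $\prod r_j^{-1}$, as required.

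For each current $J$, adjoin to \eqref{eq:cauchy} the points $\tau+\delta$ and $\tau$ with signs $+$ and $-$. For $\bar J$ use $\bar\tau$ in place of $\tau$. Multiply by the factors $S(\delta)$, and differentiate once in each $\delta$ at $0$. On the left this deletes the contraction inside each new pair. On the right it multiplies $\mathcal P$ by a sum over the partial pairings of the currents. An unpaired $J$ and a pair of $J$'s contribute
\begin{align*}
\sum_ie_i\,\partial_\tau\log S(\tau-\zeta_i)&=2i\sum_jiq_j\,\partial_\tau G_0(z,z_j),\\
\partial_\tau\partial_{\tau'}\log S(\tau-\tau')&=(2i)^2\partial_\tau\partial_{\tau'}G_0(z,z'),
\end{align*}
and likewise with $\bar\tau$ for $\bar J$. This is the formula for Gaussian integration by parts. Since $\partial_z=r^{-1}e^{-i\theta}\partial_\tau$, the prefactors are those of \eqref{eq:K} and \eqref{eq:dict}.

\subsection{The Proof of Lemma~\ref{lem:op}}
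Consider the scalar blocks of $\K$ as operators between $L^2$ spaces.

Up to phases, a block from $\D$ to $\D$ has kernel $1/(z-z')$, $1/(1-z\overline{z'})$, or a conjugate of these. The first maps $L^2(\D)$ into $H^1(\D)$, so its $j$th singular value is $O(j^{-1/2})$. The second is Hilbert--Schmidt. A block from $\partial\D$ to $\D$ sends $e^{ik\theta}$ to a bounded multiple of $r^{|k|-1/2}e^{ik\theta}$, of norm $O(|k|^{-1/2})$, and the blocks in the other direction are the transposes. Thus every block which involves $\D$ is in $\mathcal S_3$.

On $\partial\D$, the $\fa\fa$ block is the Fourier multiplier $2/(ik)$, which is in $\mathcal S_{3/2}$. The $\psi\psi$ blocks are multiples of the multiplier $\mathsf H=\sgn k$, which is not compact.

As maps from $\mathcal H^*=L^2(\D)^4\oplus(H^{1/4})^2\oplus H^{-1/4}$ to $\mathcal H$, both kinds of boundary block have singular values $O(|k|^{-1/2})$. So $\K\in\mathcal S_3(\mathcal H^*,\mathcal H)$. The operator $B_\rho$ is bounded from $\mathcal H$ to $\mathcal H^*$, since on $\partial\D$ it is smooth and exchanges $\psi$ with $\fa$. This proves the first assertion.

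Expand a trace in $\mathcal C(\K;f_1^N,\dots,f_n^N)$ into finitely many cyclic words, in which scalar blocks alternate with multiplication operators. Each multiplication on $\partial\D$ lies between one $\fa\fa$ block and one other block. So a word with $2l$ multiplications on $\partial\D$ has $l$ blocks in $\mathcal S_{3/2}$ and at least $n-2l$ further blocks in $\mathcal S_3$. As $\frac{2l}3+\frac{n-2l}3\ge1$, the word is of trace class on $L^2$. Its trace there equals its trace in $\mathcal H$, since the $e^{ik\theta}$ form an orthogonal basis of every $H^s(\partial\D)$.

The multiplication operators converge weakly as $N\to\infty$. Moreover
\begin{equation}\label{eq:weak}
\chi_i(N\theta)\,\mathsf H\,\chi_j(N\theta)\to\mathsf H\quad\text{weakly}.
\end{equation}
To see this, fix $k$ and $k'$. For large $N$ the corresponding matrix element on the left is
\[
\delta_{kk'}\Big(\sgn k+\sum_{b\in\mathbb Z\setminus\{0\}}\hat\chi_i(-b)\hat\chi_j(b)\sgn b\Big),
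\]
and the sum vanishes because $\chi_i$ and $\chi_j$ are even.

Group each $\mathsf H$ with its two neighboring multiplications. Such a group is flanked by $\fa\fa$ blocks. The word now consists of fixed operators in Schatten classes, separated by uniformly bounded operators which converge weakly. If the fixed operators have finite rank, the trace is a polynomial in matrix elements of the others, and so it converges. The general case follows by approximation and H\"older's inequality.

\subsection{The Proof of Corollary~\ref{cor:1}}
Since $\det_3(1-\K B_\rho)=Z(\rho)^2\ne0$, the operator $1-\K B_\rho$ is invertible. The cumulant generating function of $U_\ep(f)$ under the boundary sine-Gordon measure is
\[
\log\frac{Z_\ep(\rho+f)}{Z_\ep(\rho)}+\kappa_{0,\ep}(\rho,f)+\half\kappa_{0,\ep}(f,f).
\]
Take $f=\sum t_jf_j$. The first term converges uniformly near $t=0$, and so do its derivatives. They are computed from Theorem~\ref{thm:1} and the formula
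\[
d\log{\det}_3(1-T)=-\Tr\big[\big((1-T)^{-1}-1-T\big)\,dT\big].
\]

\section{The Proof of Theorem~\ref{thm:2}}

\subsection{The Radial Problem}
Let $B=B_{\rho_R}$, and put
\[
\mathbf h:=\sqrt R\,h\,(e^{-i\alpha},e^{i\alpha})^T,\qquad\Omega:=\diag(e^{2i\alpha},e^{-2i\alpha}),\qquad\Pi:=\half(1+\Omega\sigma).
\]
Then $\Pi$ is a projection of rank one, $2\pi\sigma\mathbf h\mathbf h^T=L\Pi$, and
\[
B(\psi,\bar\psi,\psi_\partial,\fa)=\big(-iR\mu\bar\psi,\ iR\mu\psi,\ -i\mathbf h\fa,\ i\mathbf h^T\psi_\partial\big).
\]
With this source, \eqref{eq:ode} becomes
\begin{equation}\label{eq:dirac}
\Big(\partial_r-\frac{k-\half}r\Big)\psi=M\sigma\bar\psi,\qquad\Big(\partial_r+\frac{k+\half}r\Big)\bar\psi=M\sigma\psi .
\end{equation}
Its solutions are spanned by
\begin{equation}\label{eq:sol}
\big(I_-(Mr)\,v,\ I_+(Mr)\,\sigma v\big),\qquad\big(K_-(Mr)\,v,\ -K_+(Mr)\,\sigma v\big)\qquad(v\in\C^2).
\end{equation}
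Only those of the first kind are square integrable. After $\psi_\partial$ and $\fa$ are eliminated by \eqref{eq:bv}, the left side of \eqref{eq:jump} minus its right side is
\begin{equation}\label{eq:bc}
\frac1k\big(A\psi(1)-A'\sigma\bar\psi(1)\big),\qquad A:=k+L\Pi,\quad A':=(k-L\Pi)\sigma .
\end{equation}
Direct multiplication gives
\begin{equation}\label{eq:alg}
\begin{gathered}
\det A=k(k+L),\qquad\det A'=-k(k-L),\\
\adj(A)A'=k^2\sigma-kL\Omega,\qquad\adj(A')A=-k^2\sigma-kL\Omega^{-1}.
\end{gathered}
\end{equation}
Hence $k^{-2}\det(AI_--A'I_+)$ is the expression in braces in Theorem~\ref{thm:2}.

\subsection{The Determinant of One Mode}
The operator $\K B$ is the direct sum of its restrictions $\K_kB$ to the modes. Transposition exchanges the modes $k$ and $-k$, and $\K$ and $B$ are antisymmetric. So these two modes have the same determinant. By Theorem~\ref{thm:1}, applied along the multiples of $\rho_R$,
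\[
Z(\rho_R)=\prod_{k>0}{\det}_3(1-\K_kB).
\]

Fix $k>0$. We reduce the determinant to a finite one by the method of Jost and Pais \cite{JP}. Let $B_\delta$ be $B$ with the bulk coupling set to zero for $r<\delta$. Then $\K_kB_\delta\to\K_kB$ in $\mathcal S_3$ as $\delta\to0$, and for $B_\delta$ we may restrict all functions to $r\ge\delta$.

On that interval $\K_k$ solves \eqref{eq:ode}--\eqref{eq:jump} with $\bar\psi(\delta)=0$. Let $\mathsf V$ solve \eqref{eq:ode} and \eqref{eq:bv} with $\psi(\delta)=\bar\psi(\delta)=0$. Then $\K_k=\mathsf V+\mathsf E\mathsf D$, where
\[
\mathsf Ev:=(r^{k-1/2}v,\,0,\,v/2,\,0)\qquad(v\in\C^2),
\]
and $\mathsf D$ takes a source to the right side of \eqref{eq:jump} minus its left side, evaluated on the solution given by $\mathsf V$.

The operator $\mathsf VB_\delta$ is Hilbert--Schmidt and block triangular, and its only nonzero diagonal block is a Volterra operator. So its spectrum is $\{0\}$, and $\det_2(1-t\mathsf VB_\delta)=1$. Consequently
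\[
{\det}_3(1-t\K_kB_\delta)=e^{\varpi(t)}\det\big(1-t\mathsf DB_\delta(1-t\mathsf VB_\delta)^{-1}\mathsf E\big),
\]
where the last determinant is $2\times2$ and $\varpi$ is a polynomial of degree at most two. This polynomial is determined by the fact that the left side is $1+O(t^3)$.

At $t=1$ the $2\times2$ matrix sends $v$ to \eqref{eq:bc}, evaluated on the solution of \eqref{eq:dirac} with $\psi(\delta)=\delta^{k-1/2}v$ and $\bar\psi(\delta)=0$. The functions $P=r^{1/2-k}\psi$ and $\bar P=r^{1/2-k}\bar\psi$ satisfy
\[
P(r)=v+M\sigma\int_\delta^r\bar P(r')\,dr',\qquad\bar P(r)=M\sigma\int_\delta^r(r'/r)^{2k}P(r')\,dr' .
\]
The kernels are bounded. So, as $\delta\to0$, the solution converges to $\nu_k$ times the first solution in \eqref{eq:sol}, locally uniformly in $M\in\C$. The $2\times2$ determinant therefore tends to $\nu_k^2k^{-2}\det(AI_--A'I_+)$.

For general $t$ we replace $(M,L)$ by $(tM,t^2L)$. Since
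\[
\nu_kI_-=1+\frac{M^2}{2(2k+1)}+O(M^4),\qquad\nu_kI_+=\frac M{2k+1}+O(M^3),
\]
the limiting determinant is $1+t^2\{2kM^2/(2k+1)^2+L/k\}+O(t^3)$. This identifies the limit of $\varpi$ and proves the theorem.

\subsection{The Proof of Corollary~\ref{cor:2}}
We use two known results. The first is Amos's inequality \cite{Amos}: for $k\ge\half$ and $x>0$,
\begin{equation}\label{eq:amos}
\frac{k+\sqrt{x^2+k^2}}x\le\frac{I_{k-1/2}(x)}{I_{k+1/2}(x)}\le\frac{k+\sqrt{x^2+(k+1)^2}}x .
\end{equation}
The second is the expansion of the Dirichlet heat trace of the unit disc (see \cite{BG}),
\[
\Theta(t)=\frac1{4t}-\frac{\sqrt\pi}{4\sqrt t}+\frac16+O(\sqrt t)\qquad(t\to0).
\]

Write $p=k/M=\sinh u$ and $y_k=I_+/I_-$. The logarithm of the $k$th factor in Theorem~\ref{thm:2} is
\begin{equation}\label{eq:three}
2\Big\{\log(\nu_kI_-)-\frac{M^2}{2(2k+1)}\Big\}+\frac{M^2}{(2k+1)^2}+\Big\{\log\mathcal W(y_k,p)-\frac Lk\Big\},
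\end{equation}
where $\mathcal W(y,p):=1-y^2+(\gamma/p)(1+y^2+2y\cos2\alpha)$. The middle terms sum to a constant times $M^2$.

For the first terms, recall that $\nu_kI_-=\prod_j(1+M^2/j^2)$ over the positive zeros $j$ of the Bessel function of order $k-\half$. The numbers $j^2$ are the Dirichlet eigenvalues of $\D$, and each occurs twice unless $k=\half$. So the first terms sum to
\[
\log I_0(M)-\frac{M^2}4+\int_0^\infty\Theta(t)\big(1-e^{-M^2t}-M^2t\big)\frac{dt}t .
\]
Insert the expansion of $\Theta$ on $(0,1)$. Up to constant multiples of $M^2$ and $O(1)$, its three terms contribute $-\half M^2\log M$, $-\pi M/2$ and $\frac13\log M$, and the rest of the integral contributes nothing. Also $\log I_0(M)=M-\half\log M+O(1)$. The first two terms of \eqref{eq:three} therefore sum to
\begin{equation}\label{eq:S1}
-\frac{M^2}2(\log M+c_1)+\Big(1-\frac\pi2\Big)M-\frac16\log M+O(1).
\end{equation}

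For the last terms, \eqref{eq:amos} gives
\[
0\le e^{-u}-y_k\le3e^{-2u}\min(1,p)/M .
\]
For $0<y\le e^{-u}$ we have $\mathcal W\ge1-e^{-2u}$ and $\mathcal W\ge(\gamma/p)(y+\cos2\alpha)^2$. Hence
\[
|\partial_y\log\mathcal W|\le\frac2{\mathcal W}+2\sqrt{\frac{\gamma}{p\mathcal W}}\le\frac C{\min(1,p)} .
\]
Replacing $y_k$ by $e^{-u}$ thus changes the sum by $O(1)$. Put
\[
f(p):=\log\mathcal W(e^{-u},p)-\frac\gamma{1+p}=\log\frac{(1-e^{-2u})\Delta(u)}{\sinh^2u}-\frac\gamma{1+p}.
\]
Near $p=0$ this is a smooth function minus $\log p$ if $\eta<\pi$, and plus $\log p$ if $\eta=\pi$. At infinity it is analytic in $1/p$ and $O(p^{-2})$. So, with $f_0:=\half\log(p^2/(1+p^2))$, one of $f\pm f_0$ is integrable and of bounded variation. Moreover $\sum_{k>0}f_0(k/M)=-\half\log\cosh\pi M$ and $\int_0^\infty f_0=-\pi/2$. It follows that
\[
\sum_{k>0}f(k/M)=M\int_0^\infty f(p)\,dp+O(1).
\]

Integration by parts gives $\int_0^\infty\cosh u\,\log(1-e^{-2u})\,du=-1$. Also, as $T\to\infty$,
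\[
\int_0^T\cosh u\,\log\Big(1+\frac{\cos\omega}{\cosh u}\Big)du=(T+1)\cos\omega+\omega\sin\omega-\frac\pi2+o(1)
\]
for $\omega\in[0,\pi]\cup i\R$. This is clear at $\omega=\pi/2$, and follows in general by differentiating and using $\int_0^\infty(\cosh u+\cos\omega)^{-1}du=\omega/\sin\omega$. In view of \eqref{eq:Delta}, we add the cases $\omega=\eta,i\vartheta$ and subtract the cases $\omega=0,\pi$. The result is
\[
\int_0^\infty f(p)\,dp=-1+\gamma(1+\log2)+\eta\sin\eta-\vartheta\sinh\vartheta .
\]
Finally, with $\gamma_E$ denoting Euler's constant,
\[
\sum_{k>0}\Big(\frac L{k+M}-\frac Lk\Big)=-L(\log M+\gamma_E+2\log2)+O(1).
\]
Together with \eqref{eq:S1}, this proves the expansion, with $c_2=\gamma_E+\log2-1$.

If $h\ne0$ and $\alpha\to\pi/2$, then \eqref{eq:uvir} gives $\pi-\eta=2\sqrt{\gamma/(\gamma+2)}\,|\cos\alpha|+O(\cos^2\alpha)$. Also $\cosh\vartheta=\gamma-\cos\eta$ changes only to second order. This gives the last assertion.

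\section{The Proof of Theorem~\ref{thm:3}}

\subsection{The Propagator in the Disc}
Let $\K^\circ(z,z')$ be $\K_\C^M(z,z')$ multiplied on the left by $\diag(e^{i\theta/2},e^{-i\theta/2})$ and on the right by $\diag(e^{i\theta'/2},e^{-i\theta'/2})$. Since $K_0(M|z|)/2\pi$ is the Green function of $M^2-4\partial\bar\partial$,
\[
\begin{bmatrix}2\bar\partial&iM\sigma\\-iM\sigma&2\partial\end{bmatrix}\K_\C^M=2\pi\sigma\,\delta_{z'} .
\]
In our coordinates $2\bar\partial=e^{i\theta}(r^{-1}\partial_\theta-i\partial_r)$. So, mode by mode, $\K^\circ$ solves \eqref{eq:dirac} with the sources of \eqref{eq:ode} added on the right. For $r>r'$, Graf's formula $K_0(M|z-z'|)=\sum_{n\in\mathbb Z}e^{in(\theta-\theta')}K_n(Mr)I_n(Mr')$ gives
\[
\K^\circ=iM\sum_ke^{ik(\theta-\theta')}\begin{bmatrix}K_-(Mr)\\-K_+(Mr)\sigma\end{bmatrix}\begin{bmatrix}I_+(Mr')\sigma&I_-(Mr')\end{bmatrix}.
\]

Let $F$ be a smooth source compactly supported in $\D$. Then $\Psi=\K_{\rho_R}F$ satisfies $\Psi=\K(F+B\Psi)$. Hence each mode of $\Psi-\K^\circ F$ is a square integrable solution of \eqref{eq:dirac}, and \eqref{eq:bc} vanishes on $\Psi$. Between bulk points we conclude that $\K_{\rho_R}=\K^\circ+\K^{\mathrm{ref}}$, where
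\begin{gather*}
\K^{\mathrm{ref}}=iM\sum_ke^{ik(\theta-\theta')}\begin{bmatrix}I_-(Mr)\\I_+(Mr)\sigma\end{bmatrix}C_k\begin{bmatrix}I_+(Mr')\sigma&I_-(Mr')\end{bmatrix},\\
C_k=-(AI_--A'I_+)^{-1}(AK_-+A'K_+).
\end{gather*}

Put $a:=\log(I_-/I_+)$ and $b:=\log(K_+/K_-)$, both odd in $k$. Keep $p=k/M=\sinh u$, and let $\iota_\pm:=I_\pm(Mr)/I_\pm$, with $\iota'_\pm$ defined likewise at $r'$. By \eqref{eq:alg} and the Wronskian relation $I_-K_++I_+K_-=1/M$,
\begin{equation}\label{eq:sum}
\frac{\K^{\mathrm{ref}}}R=-\frac{im}{2M}\sum_k\frac{e^{ik(\theta-\theta')}}{\cosh\frac{a+b}2}
\begin{bmatrix}e^{a/2}\iota_-\\e^{-a/2}\iota_+\sigma\end{bmatrix}\frac{N_k}{D_k}\begin{bmatrix}e^{-a/2}\iota_+'\sigma&e^{a/2}\iota_-'\end{bmatrix},
\end{equation}
where
\begin{align*}
D_k&=2\sinh a+\frac{2\gamma}p(\cosh a+\cos2\alpha),\\
N_k&=(e^{a/2}+\sigma e^{-a/2})(e^{-b/2}+\sigma e^{b/2})+\frac\gamma p(e^{a/2}+\Omega^{-1}e^{-a/2})(e^{-b/2}-\Omega e^{b/2}).
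\end{align*}
By \eqref{eq:amos} we have $|D_k|\ge2|p|$. In particular the inverse in $C_k$ exists.

\subsection{The Limit of the Propagator}
Uniformly in $k$ we have
\begin{equation}\label{eq:ab}
a=u+O(1/M),\qquad b=u+O(1/M).
\end{equation}
The first is \eqref{eq:amos}. For the second, write $b=b_k$. The recurrence for $K_\nu$ reads $e^{b_{k+1}}-e^{-b_k}=(2k+1)/M$. Also $b_k\le b_{k+1}$, because $K_\nu(M)=\int_0^\infty e^{-M\cosh t}\cosh\nu t\,dt$ is log-convex in $\nu$. Hence $|\sinh b_k-p|\le1/(2M)$.

Let $w$ and $w'$ range over a compact subset of $\HH$. Then $R\theta\to x$ and $R(1-r)\to y$ uniformly. By \eqref{eq:amos}, $I_n'(t)/I_n(t)=\sqrt{1+n^2/t^2}+O(1/t)$ uniformly in $n$. Therefore
\begin{equation}\label{eq:iota}
\iota_\pm=\exp\Big(-\int_{Mr}^M\sqrt{1+k^2/t^2}\,dt+O(1/M)\Big).
\end{equation}

We view \eqref{eq:sum} as a Riemann sum in $p$ with mesh $1/M$. At $a=b=u$ one has $-N_k/D_k=\RR(u)$, and $dp=\cosh u\,du$. So for $p\ne0$ the summand converges to the integrand of \eqref{eq:KH}. It remains to dominate it.

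For $|p|\ge1$, the quotient $N_k/D_k$ is bounded, and the summand is $O(e^{-c|p|})$ for some $c>0$ by \eqref{eq:iota}.

For $|p|\le1$ and $\eta<\pi$, we have $N_k=O(1/|p|)$ and $|D_k|\ge2\gamma(1+\cos2\alpha)/|p|$, where $\gamma(1+\cos2\alpha)>0$. So the summand is bounded.

For $|p|\le1$ and $\eta=\pi$, either $\gamma=0$ or $\Omega=-1$. Since $|p|\ge1/(2M)$, \eqref{eq:ab} shows that $a$ and $b$ are $O(|p|)$, and hence $N_k=2(1+\sigma)+O(|p|)$. Also $\iota_\pm=e^{-M(1-r)}+O(|p|)$ and $e^{ik(\theta-\theta')}=1+O(|p|)$. The summand is thus $\mathsf M/D_k+O(1)$ with a matrix $\mathsf M$ independent of $k$. As $D_{-k}=-D_k$, the sum of the terms $k$ and $-k$ is bounded. This pairing produces the principal value.

In all cases $R^{-1}\K^{\mathrm{ref}}\to\K_\HH-\K_\C^m$, pointwise and locally boundedly. Moreover $R^{-1}\K^\circ(z,z')$ equals $\K_\C^m(w,w')$ up to phases which tend to one.

\subsection{The Limit of the Correlations}
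On compact sets we have shown that $R^{-1}\K_{\rho_R}\to\K_\HH$ off the diagonal, with the bound $C/|w-w'|$ uniformly in $R$. For $n\ge3$, the cyclic product of $n$ such bounds has integral at most $C^n$. The traces in Corollary~\ref{cor:1} equal the corresponding integrals. To see this, mollify each localized factor, which approximates it in Schatten norm and preserves the bound. Dominated convergence now proves the theorem for $n\ge3$, and bounds the $n$th cumulant by $(n-1)!\,C^n$.

For $n=2$, note that $\K$ has the same poles as $\K^\circ$, because $z-z'=e^{i(\tau+\tau')/2}S(\tau-\tau')$. So $R^{-1}(\K_{\rho_R}-\K)$ is locally $O(1+|\log|w-w'||)$, and the second trace in Corollary~\ref{cor:1} converges in the same way. If the supports are disjoint, then $\kappa_{0,\ep}$ tends to $\mathcal C(\K;\cdot)$ by Lemma~\ref{lem:wick}, and the stated formula follows.

Finally, suppose that $f$ involves only currents. Its variance converges, since $\kappa_{0,\ep}(f^R,f^R)$ tends to the corresponding variance for the Neumann free field on $\HH$. For the mean, $\kappa_{0,\ep}(\rho_R,f^R)=0$, and $B_f$ sees only the $\psi_+\psi_-$ and $\bar\psi_+\bar\psi_-$ entries of a kernel. These entries vanish for $\K B\K$, since $B$ never joins a symbol of sign $+$ to one of sign $-$. For $\K^\circ-\K$ they are continuous and vanish on the diagonal. A trace class operator with a continuous kernel has the integral of its diagonal as its trace. So, after $\ep\to0$, the mean is $-\half\int\Tr\big(\K^{\mathrm{ref}}(z,z)B_{f^R}(z)\big)$, which converges as $R\to\infty$.

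Thus all cumulants of a smeared gradient converge, and their limits are at most $(n-1)!\,C^n$ in modulus. The method of moments gives convergence in law.

\subsection{The Proof of Corollary~\ref{cor:3}}
The term $\K_\C^m$ satisfies the bound. Choose $0<\omega_0<\min(\pi/2,\pi-\eta)$ with $m\sin\omega_0\ge m'$. By \eqref{eq:Delta}, $\RR$ is holomorphic and bounded for $|\operatorname{Im}u|\le\omega_0$. So we may move the contour in \eqref{eq:KH} to $\R+i\omega$, where $|\omega|\le\omega_0$. At $u+i\omega$ the exponential has modulus
\[
\exp\big(-m\cosh u\,\{(x-x')\sin\omega+(y+y')\cos\omega\}\big).
\]
For a suitable $\omega$, the expression in braces is at least $|w-\overline{w'}|\sin\omega_0$. Since $|w-\overline{w'}|\ge|w-w'|\ge1$, integrating over $u$ proves the corollary.

\end{document}
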